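# A Trichotomy for Block-Structured Integer Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which block structures make integer programming with small coefficients tractable. Take any subgraph-closed class of block patterns, with the block size and the largest coefficient as parameters. Then integer programming is either fixed-parameter tractable, or in XP and W[1]-hard, or NP-hard for $2\times2$ blocks with entries in $\{-1,0,1\}$. Explicit forbidden subgraphs decide which case holds. The fixed-parameter case contains $n$-fold, tree-fold, multistage stochastic and 4-block programs. It also contains programs in which layers of linking variables and linking constraints alternate any fixed number of times. The main tool is an equitable splitting theorem for integer solutions.

## 1. Introduction

Chen and Marx [CM] proved that tree-fold integer programming is fixed-parameter tractable (FPT), and asked whether more general matrix structures are FPT as well. We give a complete answer for block structures.

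### 1.1 Setting

We consider
$$\min\{f(x): Ax=b,\ l\le x\le u,\ x\in\mathbb Z^n\}. \tag{IP}$$
Here $A\in\mathbb Z^{m\times n}$ has entries of absolute value at most $\Delta\ge1$, and $b$ and $l\le u$ are integral. The objective $f(x)=\sum_c f_c(x_c)$ is separable convex, with integer-valued $f_c$ given by evaluation oracles. The input includes an integer $F\ge\sum_c\max_{[l_c,u_c]}|f_c|$. We write $|I|$ for the binary input length and $N=m+n$.

The rows and the columns come partitioned into groups of at most $k$ members, and $k$ is the *block size*. The *pattern* of $A$ is the bipartite graph with a *row vertex* for each row group, a *column vertex* for each column group, and an edge for each nonzero block. For $k=1$ it is the incidence graph of $A$.

A *class* $\mathcal G$ is a set of patterns closed under subgraphs and under isomorphisms that preserve the two vertex types. Closure under subgraphs means that blocks may be zero and groups may be absent. IP($\mathcal G$) denotes (IP) restricted to patterns in $\mathcal G$.

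### 1.2 Previous results

FPT algorithms are known for $n$-fold [HOR], tree-fold [CM] and multistage stochastic programs [AH], and for bounded primal or dual treedepth [KLO, EHK, E+].

For 4-block programs, only XP algorithms were known for a long time [HKW]. In 2026, building on work of Ligthart [L], they were shown to be FPT by Jansen, Ohnesorge and Wambsganz [JOW] and by Koutecký, Lassota and Ligthart [KLL]. The most general previous FPT result for block patterns is in [KLL]. It covers a matrix of bounded primal or dual treedepth with boundedly many additional columns.

On the negative side, small coefficients do not prevent NP-hardness for bounded treewidth [GO], for path-like matrices [B+], or for incidence treedepth five [EG+]. To our knowledge, no classification was known.

### 1.3 New results

Let $t\ge2$. We use two kinds of subgraphs.

- A **$t$-theta** consists of a column vertex $z$ and a row vertex $r$, its *ends*, joined by $t$ internally disjoint paths of length at least 3, its *strands*.
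- A *petal at $h$* is a $t$-theta together with a *stem*: a path from $h$ to $z$ or $r$ that meets the theta only in its last vertex. We allow $h=r$ but not $h=z$. A **$t$-flower** consists of $t$ petals at $h$ that pairwise meet only in $h$. It is a *row flower* or a *column flower* according to the type of $h$.

**Definition.** A pattern with no path on more than $t$ vertices is

- **$t$-tame** if it contains no $t$-theta;
- **$t$-almost tame** if each component has at most $t$ column vertices that are ends of $t$-thetas;
- **$t$-moderate** if it contains no column $t$-flower.

A class is *tame*, *almost tame* or *moderate* if one value of $t$ works for all its members. For classes, each property implies the next.

**Theorem 1 (trichotomy).** *Let $\mathcal G$ be any class.*

1. *If $\mathcal G$ is almost tame, then IP($\mathcal G$) is FPT in $(k,\Delta)$. More precisely, $t$-almost tame instances can be solved in time $g(t,k,\Delta)\,|I|^{O(1)}$, with $g$ computable and an absolute constant in the exponent.*
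2. *If $\mathcal G$ is moderate but not almost tame, then IP($\mathcal G$) can be solved in time $g(k,\Delta)\,|I|^{\mathrm{poly}(k)}$. Feasibility is W[1]-hard in $k$, even for $\Delta=1$.*
3. *If $\mathcal G$ is not moderate, then feasibility is NP-hard for $k=2$ and $\Delta=1$.*

Matrices of bounded primal or dual treedepth are tame, because their paths are bounded and one side of the pattern has bounded degree. Adding boundedly many columns to a tame class gives an almost tame class. So part 1 contains the FPT classes listed above.

The containment is strict. Every forest of bounded depth is tame, whatever its degrees. A tame program may therefore be an $n$-fold combination of two-stage programs whose scenarios are again $n$-fold programs, and so on. Such programs have unbounded primal and dual treedepth even after boundedly many rows and columns are deleted. An example for part 2 is an arbitrary number of 4-block programs tied together by $k$ linking constraints.

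The same subgraphs govern Graver bases. Let $\Gamma_{k,\Delta}(N)$ be the largest entry of a Graver element, over matrices of IP($\mathcal G$) with parameters $k,\Delta$ and at most $N$ rows and columns in total.

**Theorem 2 (Graver growth).** *Fix $k$ and $\Delta$. If $\mathcal G$ is tame, then $\Gamma_{k,\Delta}$ is bounded. If $\mathcal G$ is moderate but not tame, then $\Omega(N)\le\Gamma_{k,\Delta}(N)\le N^{O(1)}$. If $\mathcal G$ is not moderate, then $\Gamma_{2,1}(N)\ge2^{\Omega(\sqrt N)}$.*

Thus, unless P = NP, a class is polynomial-time solvable for all fixed $k,\Delta$ exactly when its Graver elements are polynomially bounded for all fixed $k,\Delta$.

Our upper bounds rest on the next theorem. Write $y\sqsubseteq x$ if $y_cx_c\ge0$ and $|y_c|\le|x_c|$ for all $c$.

**Theorem 3 (equitable splitting).** *There are positive integers $M,K$, computable from $t,k,\Delta$, with the following property. If $A$ is $t$-tame, $q\ge1$, $x\in\mathbb Z^n$ and $Ax\equiv0\pmod{qM}$, then $x=y^1+\dots+y^q$ for integer vectors satisfying*
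$$y^j\sqsubseteq x,\qquad Ay^j=Ax/q,\qquad \|y^j-x/q\|_\infty\le K .$$

Ligthart [L] proved splittings with the first two properties for $n$-fold and related matrices. The third property is what allows an induction through alternating layers.

Our constants grow like a tower in $t$. For tree-fold, multistage and 4-block programs the parameter dependence is elementary [EHK, KR, KLL]. With alternation this is impossible.

**Theorem 4.** *Let $\Delta=3$, and consider patterns that are trees with no path on more than $t$ vertices. Already for $k=1$, Graver elements can be as large as a tower of twos of height $\Omega(t)$. Unless FPT = W[1], feasibility cannot be decided in time $g(t+k)|I|^{O(1)}$ for any elementary function $g$.*

The classification concerns patterns whose blocks may be filled arbitrarily. It does not classify restrictions on the values of entries, such as total unimodularity, or the case where only $k=1$ is allowed.

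## 2. Preliminaries

The *Graver elements* of $A$ are the $\sqsubseteq$-minimal nonzero vectors of $\ker A\cap\mathbb Z^n$. The *circuits* are the primitive integer kernel vectors of minimal support. Every circuit is a Graver element.

A sum is *conformal* if all its terms lie in one orthant. Every kernel vector is a conformal nonnegative real combination of at most $n$ circuits. Every integer kernel vector is a conformal nonnegative integer combination of at most $2n$ Graver elements [CFS].

Let $\hat A=(A\mid I)$, with the new columns grouped like the rows. This adds a pendant vertex at each row vertex of the pattern. Thetas and flowers have minimum degree at least two, so each of our three properties passes from $A$ to $\hat A$, with $t+2$ in place of $t$.

Given a pattern with no path on more than $t$ vertices, fix a depth-first search forest. For a vertex $v$, define:

- $D_v$, the set consisting of $v$ and its descendants;
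- $P_v$, the set of its proper ancestors;
- $\partial v$, the set of neighbours of $D_v$ outside $D_v$;
- $X_v$, the set of variables in the groups of $D_v\cup P_v$.

Then $|P_v|<t$, the set $D_v$ induces a connected subgraph, and $\partial v\subseteq P_v$. In particular, rows in $D_v$ involve only variables in $X_v$.

## 3. Equitable splitting

We need one lemma for subprograms linked by constraints and one for subprograms linked by variables. The first is in the spirit of the colorful Steinitz lemma [OPW].

**Lemma 5 (balancing).** *Let $e_{ij}\in\mathbb R^d$, for $i$ in a finite set and $j\in[q]$, satisfy $\|e_{ij}\|_\infty\le K$ and $\sum_je_{ij}=0$. There are permutations $\pi_i$ of $[q]$ such that every $S_j=\sum_i e_{i,\pi_i(j)}$ satisfies $\|S_j\|_\infty\le2d^2K$.*

*Proof.* Choose the permutations to minimize $\sum_j\|S_j\|_2^2$. Fix $j\ne j'$ and put $\delta_i=e_{i,\pi_i(j)}-e_{i,\pi_i(j')}$.

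A vertex of the polytope $\{\varepsilon:\ -1\le\varepsilon_i\le1,\ \sum_i\varepsilon_i\delta_i=0\}$ has at most $d$ coordinates outside $\{-1,1\}$. Rounding these to a nearest sign gives signs with $\|\sum_i\varepsilon_i\delta_i\|_\infty\le2dK$.

Swap $\pi_i(j)$ and $\pi_i(j')$ whenever $\varepsilon_i=-1$. This preserves $S_j+S_{j'}$ and replaces $S_j-S_{j'}$ by $\sum_i\varepsilon_i\delta_i$. Minimality and the parallelogram law therefore give $\|S_j-S_{j'}\|_2\le2d^2K$. The $S_j$ have mean zero, so the claim follows. ∎

For the second lemma we use **Klein's lemma** [K]: if finitely many nonempty multisets of vectors in $\{0,\dots,K\}^d$ have equal sums, then they have nonempty submultisets with equal sums, each of size at most a computable bound $C(d,K)$.

**Lemma 6 (synchronization).** *For positive integers $d,K$ there is a computable $R=R(d,K)$ with the following property. Suppose finitely many sequences in $\mathbb Z^d$ have length $qR$ and the same mean $\mu$, and all terms are within $\ell_\infty$-distance $K$ of $\mu$. Then each sequence can be partitioned into $q$ groups of $R$ terms so that, for each $j$, the $j$-th groups of all sequences have the same sum.*

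*Proof.* Subtract $\lceil\mu\rceil-K\mathbf 1$ from each term and append a coordinate equal to 1. The terms now lie in $\{0,\dots,2K\}^{d+1}$, and equal sums imply equal cardinalities. Put $C=C(d+1,2K)$ and $R=C\cdot C!$.

Apply Klein's lemma, remove the submultisets it gives, and repeat until nothing remains. Each round removes the same number of terms, with the same sum, from every sequence. Call this number the size of the round. The sizes lie in $[C]$ and total $qR$.

It remains to combine rounds into groups of total size $R$. Suppose the unused rounds have total size at least $2R$. Collect rounds of equal size into bundles of total size $C!$. The leftover rounds total less than $C\cdot C!=R$, so there are at least $C$ bundles, and $C$ bundles form a group. Repeat until the unused rounds total $R$. These form the last group. ∎

### Proof of Theorem 3

By negating columns, assume $x\ge0$.

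Call a vertex $w$ *mixed* if $\partial w$ contains both a row vertex and a column vertex. **Every vertex $v$ has fewer than $t^3$ mixed children.** Indeed, if a column vertex $z$ and a row vertex $r$ lie in $\partial w$, then there is a $z$–$r$ path with nonempty interior in $D_w$. As there is no $t$-theta, each of the at most $t^2$ pairs $(z,r)$ in $P_v\cup\{v\}$ occurs for at most $t-1$ children.

A *$(q,K)$-splitting at $v$* is a family of nonnegative integer vectors $y^1,\dots,y^q$, indexed by $X_v$ and summing to $x$ on $X_v$, whose errors $e^j=y^j-x/q$ satisfy:

- **(S1)** $\sum_cA_{ic}e^j_c=0$ for each row $i$ in $D_v$;
- **(S2)** $|e^j_c|\le K$ for each $c\in X_v$;
- **(S3)** $\bigl|\sum_{c\text{ in }D_v}A_{ic}e^j_c\bigr|\le K$ for each row $i$ in $P_v$.

We call the sums in (S3) *leaks*. We prove the following by induction on $\ell$.

> There are $M_\ell,K_\ell$ such that, whenever $Ax\equiv0\pmod{qM_\ell}$, every vertex of height at most $\ell$ has a $(q,K_\ell)$-splitting.

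Leaves have height 1, so the case $\ell=0$ is vacuous, with $M_0=K_0=1$. For the inductive step put $d=kt$ and
$$K'=2d^2K_{\ell-1},\qquad R_1=R(d,K'),\qquad K''=(t^3+d\Delta)R_1K',\qquad R_2=R(d,K''),$$
$$M_\ell=M_{\ell-1}R_1R_2,\qquad K_\ell=R_2K''.$$

Let $v$ have height at most $\ell$. Let $U$ be the set of variables and $W$ the set of rows in $P_v\cup\{v\}$. Both have size at most $d$. Put $Q=qR_1R_2$. By induction, each child of $v$ has a $(Q,K_{\ell-1})$-splitting.

*Step 1: children linked only by constraints.* Consider the children $w$ for which $\partial w$ contains no column vertex. The rows in $D_w$ do not involve $U$, so we discard the $U$-coordinates of their splittings. For each such child, the $Q$ leak vectors in $\mathbb R^W$ sum to zero. By Lemma 5, we can reorder these splittings and concatenate them into one family whose total leaks are at most $K'$.

Extend this family to $U$ by dividing each $x_c$ into $Q$ integers that differ by at most one. If there are no such children, the family has only these coordinates.

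*Step 2: agreement on shared variables.* Take the family from Step 1 and the splittings of all other children. Their restrictions to $U$ have the same mean and errors at most $K'$. Apply Lemma 6 to these restrictions, and in every family replace each group of $R_1$ vectors by its sum.

The families now agree on $U$ term by term, and their other coordinates are disjoint. They glue to $qR_2$ vectors on $X_v$ that sum to $x$. Measured from $x/(qR_2)$, their coordinate errors are at most $R_1K'$, and they satisfy (S1) for all rows in $D_v\setminus\{v\}$.

Now consider a row in $W$. A child with no row vertex in $\partial w$ has zero leak. So only the family from Step 1 and the mixed children leak, and together they contribute at most $t^3R_1K'$. Any subset of the variables in $U$ contributes at most $d\Delta R_1K'$. Hence both the total error in this row and the part of it coming from $D_v$ are at most $K''$.

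*Step 3: the rows of $v$.* Suppose $v$ is a row vertex, and let $B$ be its submatrix of rows. The $qR_2$ vectors $By^j$ are within $K''$ of their mean $\mu=Bx/(qR_2)$, which is integral by assumption. Apply Lemma 6 to this sequence and the constant sequence $\mu,\dots,\mu$. We obtain $q$ groups of $R_2$ vectors, and in each group $\sum By^j=R_2\mu=Bx/q$. If $v$ is a column vertex, form $q$ groups of size $R_2$ arbitrarily.

Summing each group gives a $(q,K_\ell)$-splitting at $v$, which completes the induction. Concatenating the splittings at the roots proves the theorem, with $M=M_t$ and $K=K_t$. ∎

Define
$$\|g\|_A=\max\Bigl(\|g\|_\infty,\ \max_i\sum_c|A_{ic}g_c|\Bigr).$$

**Corollary 7.** *If $A$ is $t$-tame, then every Graver element $g$ has $\|g\|_A$ bounded by a computable function of $t,k,\Delta$.*

*Proof.* Assume $g\ge0$, and let $|A|$ be the entrywise absolute value of $A$. Then $g'=(g,|A|g)$ is a Graver element of
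$$\begin{pmatrix}A&0\\|A|&-I\end{pmatrix}.$$
This matrix is $(t+2)$-tame with block size $2k$. Apply Theorem 3 to $g'$ with $q=2$. By minimality one of the two parts is zero, so $\|g\|_A=\|g'\|_\infty\le2K$. ∎

## 4. The fixed-parameter algorithm

The next lemma adapts standard Graver augmentation [HOW, E+] to the norm $\|\cdot\|_A$.

**Lemma 8.** *Suppose the pattern has no path on more than $t$ vertices. Given $K\ge1$ such that $\|g\|_{\hat A}\le K$ for all Graver elements $g$ of $\hat A$, we can solve (IP) in time $(2K)^{O(kt)}|I|^{O(1)}$.*

*Proof.* It suffices to optimize a program with matrix $\hat A$ from a given feasible point. We can then start at $(x,s)=(l,b-Al)$ and minimize $\|s\|_1$, with bounds $|s_i|\le\|b-Al\|_\infty$. If the minimum is zero, we fix $s=0$ and minimize $f$.

So let $x$ be feasible for a program with matrix $\hat A$, and let $\alpha$ be a positive integer. Give an integer vector $y$ the separable cost $f(x+\alpha y)-f(x)$, which is infinite if a bound is violated. We find a kernel vector that costs no more than any Graver element, by dynamic programming on the search forest.

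A state at $v$ specifies the values of the variables in $P_v$, and the contribution of the variables in $D_v$ to each row in $P_v$. All these numbers lie in $[-K,K]$. For each state we store the cheapest assignment found that satisfies the rows in $D_v$.

To process $v$, enumerate the values of its own variables and merge its children one at a time. While merging, keep only partial contributions in $[-K,K]$ to the rows in $P_v\cup\{v\}$. Finally check the rows of $v$. There are $(2K)^{O(kt)}$ states. Every partial row sum of a Graver element lies in $[-K,K]$, so the result has the required cost.

Run this for every power of two $\alpha\le\|u-l\|_\infty$ and take the best step. To measure progress, let $x^*$ be optimal and write $x^*-x$ as a conformal sum of at most $2N$ terms $\alpha_ig_i$, with Graver elements $g_i$ and positive integers $\alpha_i$. Separable convexity gives
$$\sum_i\bigl(f(x)-f(x+\alpha_ig_i)\bigr)\ge f(x)-f(x^*).$$
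By convexity, rounding $\alpha_i$ down to a power of two retains at least half of a positive gain. Each step thus closes at least a $1/(4N)$ fraction of the gap. Since $f$ is integer-valued, polynomially many steps suffice. ∎

By Corollary 7 and Lemma 8, tame programs are FPT. To add columns, we follow the value-function method of [C+, L, JOW, KLL], with Theorem 3 as the new input. We cite two facts.

**(F1)** [KLL, Lemma 1; see also JOW] If $\psi:\mathbb Z^p\to\mathbb R$ satisfies $2\psi(w)\le\psi(w-e)+\psi(w+e)$ for all $w,e\in\mathbb Z^p$, then $w\mapsto\psi(2pw)$ is the restriction of a convex function.

**(F2)** [VGZC] The restriction of a convex function to the points of $\mathbb Z^p$ in a ball of radius $\rho\ge2$ can be minimized in time $2^{O(p^2\log(p+1))}(\log\rho)^{O(1)}$, using only comparisons of its values at those points.

**Proposition 9.** *Let $A=(B\mid A_0)$, where $A_0$ is $t$-tame with parameters $k,\Delta$, and $B$ has $p$ columns with arbitrary integer entries. Then (IP) can be solved in time $g(p,t,k,\Delta)|I|^{O(1)}$.*

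*Proof.* Assume $p\ge1$. Write the variables as $(z,x)$ and the objective as $f'(z)+f''(x)$. Put $\Omega=2F+1$. Extend each summand of $f'$ beyond its bounds, with slope $-\Omega$ on the left and $\Omega$ on the right. It remains convex. For $z\in\mathbb Z^p$ define
$$\psi(z)=f'(z)+\min\{f''(x)+\Omega\|s\|_1:\ A_0x+s=b-Bz\},$$
where $x$ ranges over the integer vectors within its bounds.

This value is finite. It can be computed in FPT time, since $\hat A_0$ is tame and the bounds on $x$ give bounds on $s$. Any violation of an equation or of a bound on $z$ costs at least $\Omega$. So if (IP) is feasible, minimizing $\psi$ over any finite set containing the box of $z$ yields an optimal solution.

Let $M$ be the constant of Theorem 3 for $\hat A_0$. For $z,e\in\mathbb Z^p$, let $y^-$ and $y^+$ be optimal pairs $(x,s)$ at $z-Me$ and $z+Me$. Then $\hat A_0(y^+-y^-)=-2MBe$. Theorem 3 gives a conformal sum $y^+-y^-=y^1+y^2$ with $\hat A_0y^j=-MBe$.

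Both $y^-+y^1$ and $y^-+y^2$ are feasible pairs at $z$. In every coordinate they lie between $y^-$ and $y^+$, and their sum is $y^-+y^+$. Separable convexity gives
$$2\psi(z)\le\psi(z-Me)+\psi(z+Me).$$

By (F1), for each $a\in\{0,\dots,2pM-1\}^p$ the function $w\mapsto\psi(a+2pMw)$ is the restriction of a convex function. Minimize each of these by (F2), on the ball of radius $p(\|l\|_\infty+\|u\|_\infty+2)$ about the origin. Together these searches cover the box of $z$. Return the best solution if it is feasible, and report infeasibility otherwise. ∎

**Proof of Theorem 1(1).** Treat the components separately. Use maximum flow to find the column vertices that are ends of $t$-thetas. They hold at most $kt$ variables, and deleting them leaves a $t$-tame pattern. Apply Proposition 9. ∎

## 5. Moderate patterns

Let $\gamma(E)$ be the largest $\ell_1$-norm of a Graver element of a matrix $E$, or 1 if there is none. The first lemma is standard; compare [EHK].

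**Lemma 10.** *If $E'$ is obtained from $E$ by adding at most $\rho$ rows with entries bounded by $\Delta$, then $\gamma(E')\le\gamma(E)\,(2\rho\Delta\gamma(E)+1)^\rho$.*

*Proof.* Let $C$ be the added rows. Write a Graver element of $E'$ as a conformal sum $g_1+\dots+g_s$ of Graver elements of $E$. The vectors $Cg_i$ have $\ell_\infty$-norm at most $\Delta\gamma(E)$ and sum to zero. By minimality, no nonempty proper subfamily sums to zero.

By the Steinitz lemma [GS], they can be ordered so that all partial sums have norm at most $\rho\Delta\gamma(E)$. The $s$ nonempty partial sums are distinct, which bounds $s$. ∎

**Lemma 11.** *Let $E=(B\mid A_0)$ have at most $N$ rows and columns and entries bounded by $\Delta$. Suppose $A_0$ is $t$-tame and $B$ has at most $p$ columns, where $p\ge1$. Then $\gamma(E)\le(cN)^{p+3}$ for a computable $c=c(p,t,k,\Delta)$.*

*Proof.* By Corollary 7, some $K$ bounds the entries of all circuits of $\hat A_0$. Put $\kappa=K!$ and $\beta=\kappa KN\Delta$.

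Let $H$ be a column basis of $\hat A_0$. Then $\kappa H^{-1}$ is integral, with entries bounded by $\kappa K$. Indeed, each identity column either belongs to $H$, or is expressed in this basis by ratios of entries of a circuit.

Let $(z,x)$ be a circuit of $E$. If $z=0$, its entries are bounded by $K$. Otherwise the columns in the support of $x$ are independent, and we extend them to a basis $H$ of $\hat A_0$. Let $B'$ consist of the columns in the support of $z$. The matrix $C=\kappa H^{-1}B'$ is integral, with entries bounded by $\beta$.

Split the rows of $C$ into $C_1$, corresponding to the support of $x$, and the rest, $C_2$. The kernel vectors $(z',x')$ supported within the support of $(z,x)$ are exactly the solutions of
$$\kappa x'=-C_1z',\qquad C_2z'=0.$$
They form a line. By Cramer's rule, $C_2z'=0$ has a nonzero integer solution with entries bounded by $(p\beta)^p$. Then $(\kappa z',-C_1z')$ is a nonzero integer multiple of $(z,x)$. So all circuits of $E$ have entries bounded by $(p\beta)^{p+1}$.

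A Graver element is a conformal combination of at most $N$ circuits, and by minimality each coefficient is at most 1. Hence $\gamma(E)\le N^2(p\beta)^{p+1}$. ∎

**Proposition 12.** *If $A$ is $t$-moderate, then $\gamma(A)\le(cN)^{(2kt)^{O(t)}}$ for a computable $c=c(t,k,\Delta)$.*

*Proof.* Let $A_v$ be the submatrix with the rows in $D_v$ and the columns $X_v$. Let $U$ be the set of variables in $P_v\cup\{v\}$. Call a child $w$ of $v$

- *free* if $\partial w$ contains no column vertex;
- *exceptional* if it is not free and $D_w$ contains a $(t+1)$-theta;
- *ordinary* otherwise.

**There are fewer than $t^2$ exceptional children.** Otherwise some column vertex $h\in P_v\cup\{v\}$ lies in $\partial w$ for $t$ of them. For each of these, take a shortest path from $h$ through $D_w$ to the theta. If it ends inside a strand, prolong it along that strand to an end of the theta, and drop that strand from the theta. Otherwise drop any strand. This gives a column $t$-flower, a contradiction.

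Form the direct sum $E$ of the following matrices:

- for each free child $w$, the matrix $A_w$ without its zero columns $U$;
- for each exceptional child $w$, the matrix $A_w$ with a private copy of $U$;
- one matrix consisting of the rows and variables in all sets $D_w$ with $w$ ordinary, together with the columns $U$.

The last summand is a $(t+1)$-tame matrix with at most $kt$ additional columns, so Lemma 11 applies to it. A Graver element of a direct sum is supported in one summand. Hence
$$\gamma(E)\le\max\Bigl((c'N)^{kt+3},\ \max_w\gamma(A_w)\Bigr)$$
for a computable $c'=c'(t,k,\Delta)$.

Now add the rows of $v$, if any, and equations identifying each private copy of $U$ with $U$. These are at most $\rho=2kt^3$ rows. The Graver elements of the resulting matrix are those of $A_v$, with some coordinates duplicated. Lemma 10 gives
$$\gamma(A_v)\le\bigl(3\rho\Delta\,\gamma(E)\bigr)^{\rho+1}.$$
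Iterating over the at most $t$ levels proves the bound. ∎

Apply Proposition 12 to $\hat A$. Since $\|g\|_{\hat A}\le\Delta\|g\|_1$, Lemma 8 gives **the algorithm in Theorem 1(2)**. Corollary 7 and Proposition 12 give **the upper bounds in Theorem 2**.

## 6. Obstructions and hardness

Call a class *short* if its paths have bounded length.

### 6.1 Finding flowers

**Lemma 13.** *A short class that is not almost tame contains a $t$-flower for every $t$.*

*Proof.* Suppose all paths have at most $\lambda$ vertices. Take $T$ sufficiently large in terms of $t$ and $\lambda$. Some connected member of the class has more than $T$ column vertices that are ends of $T$-thetas. For each such vertex $z$, fix a $T$-theta and call its row end $r(z)$.

We first find a *skeleton*. This consists of a vertex $h$, distinct vertices $z_1,\dots,z_t\ne h$ of the above kind, and paths $S_i$ from $h$ to the pair $\{z_i,r(z_i)\}$, with two properties:

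- $S_i$ meets this pair only in its last vertex;
- the sets $V(S_i)\cup\{z_i,r(z_i)\}$ pairwise meet only in $h$.

If one row vertex equals $r(z)$ for $t$ choices of $z$, take it as $h$ and use paths of length zero.

Otherwise select at least $T/t$ vertices $z$ with distinct $r(z)$. In a rooted spanning tree, take the union of the paths from the root to these vertices. This tree has depth at most $\lambda$, so for large $T$ some vertex $h$ has at least $3t+1$ children in it. We obtain $3t+1$ paths from $h$ to selected vertices $z_i\ne h$, pairwise meeting only in $h$. Discard the index with $r(z_i)=h$, if there is one.

Draw an arc from $i$ to $j\ne i$ if $r(z_i)$ lies on path $j$. All out-degrees are at most one, so the underlying graph is 3-colourable. Keep $t$ indices of one colour. If path $i$ contains $r(z_i)$, cut it off there. This gives a skeleton.

Finally, choose $t$ strands from each of the $t$ thetas, one strand at a time. We require the interior of each to avoid the skeleton and all earlier strands. At most $t(\lambda+2)+t^2\lambda$ vertices must be avoided, and each blocks at most one strand of a given theta. For large $T$ the choice is always possible. ∎

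Suppose a short class contains row $t$-flowers for all $t$, or column $t$-flowers for all $t$. Strands and stems have only finitely many possible lengths. By the pigeonhole principle and closure under subgraphs, there are a fixed strand length and a fixed stem length such that the class contains the corresponding $t$-flower for every $t$. These flowers have $O(t^2)$ vertices and can be constructed in polynomial time. Our reductions therefore need no computability assumption on $\mathcal G$.

### 6.2 A theta multiplies

To *wire* a vector along a path between column vertices, place a copy of it at each column vertex of the path. At each row vertex of the path, place equations identifying the two adjacent copies.

In a theta with ends $z,r$, call the neighbour of $r$ on a strand the *tip* of that strand. Place a vector $\xi$ at $z$ and wire it to $p$ tips. The equations at $r$ can then use $p\xi$, written as a sum of $p$ copies. Simulating large coefficients by copies is an idea used in [EG+].

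In a petal with $h\ne r$ we also fix a *channel*, a path from $h$ to $r$. If the stem ends at $r$, the channel is the stem. Otherwise it is the stem followed by one reserved strand.

In the constructions below, all coefficients lie in $\{-1,0,1\}$. Auxiliary variables receive bounds large enough to be redundant, and unused vertices are deleted.

### 6.3 Hardness in Theorem 1(2)

Let $\mathcal G$ be moderate but not almost tame. By Lemma 13, it contains arbitrarily large row flowers.

We reduce from Unary Bin Packing, which is W[1]-hard in the number $k$ of bins [JKMS]. Let the item sizes be $p_i$ and the capacity be $C$. After rejecting overfull instances and adding unit items, we may assume $\sum_ip_i=kC$. A packing then corresponds to vectors $\xi_i\in\{0,1\}^k$ with
$$\mathbf 1^{\mathsf T}\xi_i=1\quad\text{for all }i,\qquad\qquad\sum_ip_i\xi_i=C\mathbf 1.$$

Use one petal for each item. Put $\xi_i$ at its column end $z$ and wire it to $p_i$ tips. Put the equation $\mathbf 1^{\mathsf T}\xi_i=1$ at the neighbour of $z$ on a further strand.

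If $r=h$, then $p_i\xi_i$ is already available at $h$. Otherwise put a vector $\eta_i$ at the channel vertex next to $r$, impose $\eta_i=p_i\xi_i$ at $r$, and wire $\eta_i$ to the channel vertex next to $h$. Put the $k$ bin equations at $h$.

The block size is at most $2k$. The construction has polynomial size because the input is unary. ∎

### 6.4 Proof of Theorem 1(3)

*Case 1: $\mathcal G$ is not short.* Then it contains all paths. We use the familiar encoding of Subset Sum by repeated doubling; compare [GO].

Each column vertex holds a pair $(y,s)$. Each row vertex holds at most two equations relating consecutive pairs. We use three operations.

- *Restart:* keep $s$, and let the new $y$ have bounds $0\le y\le1$.
- *Add:* $(y,s)\mapsto(y,s+y)$.
- *Double:* $(y,s)\mapsto(y,y-s)\mapsto(2y-s,s)\mapsto(2y,s)$.

The three doubling steps send $(\alpha,\beta)$ to $(\alpha,\alpha-\beta)$, $(\alpha+\beta,\alpha-\beta)$ and $(\alpha+\beta,\beta)$, respectively. So all coefficients lie in $\{-1,0,1\}$.

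For each input number, restart and scan its bits from the least significant one. At each bit, add if the bit is 1, and then double. This increases $s$ by either zero or the input number. Use bounds to fix the first $s$ to zero and the last $s$ to the target.

*Case 2: $\mathcal G$ is short.* Then it contains arbitrarily large column flowers. We use the encoding of 3-SAT by simultaneous incongruences [SM]. Assume each clause has three distinct variables.

Associate the $j$-th Boolean variable with the $j$-th prime $p_j$, and let $0\le x<\prod_jp_j$. For each $j$, require $x\bmod p_j\in\{0,1\}$. By the Chinese remainder theorem, such integers $x$ correspond to truth assignments. A clause on variables $a,b,c$ forbids one residue $\rho$ modulo $\mu=p_ap_bp_c$.

Each of these conditions has the form
$$x=\mu\xi+\sigma,$$
where $\xi$ is an integer, $\mu$ is polynomially bounded, and $\sigma$ is an integer in an interval. The interval is $[0,1]$ for a variable and $[\rho+1,\rho+\mu-1]$ for a clause.

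Put $x$ at $h$ and use one petal for each condition. Wire $x$ along the channel to the vertex next to $r$. Put $\xi$ at $z$ and wire it to $\mu$ tips. Put $\sigma$ on a further tip and the equation at $r$. Every vertex holds at most two variables or one equation. ∎

### 6.5 Lower bounds in Theorem 2

If $\mathcal G$ is not short, take a chain of $j$ doublings, so that $N=O(j)$. A kernel vector is determined by its first pair. The one starting with $(1,0)$ is therefore a Graver element, and it has an entry $2^j$.

If $\mathcal G$ is short but not moderate, realize the equations $x=\mu\xi_\mu$ for $\mu=1,\dots,j$ on a column flower, with $N=O(j^2)$. The integer kernel has a single generator. In it $x=\operatorname{lcm}(1,\dots,j)$, which is at least $2^{j-1}$ [N].

If $\mathcal G$ is short but not tame, realize $\eta=p\xi$ on a $(p+1)$-theta, with $\eta$ on the spare tip. Here $k=\Delta=1$ and $N=O(p)$, and the generator of the kernel has an entry $p$. ∎

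## 7. The tower is necessary

**Proof of Theorem 4.** A *$p$-switch* is a system $Ax=0$, $0\le x\le u$, with $k=1$ and $\Delta\le3$, such that:

- its only integer solutions are $0$ and $u$;
- its pattern is a tree, rooted at an *output* variable $y$ with upper bound $p$.

We construct $p$-switches of size $O(p^2)$ and depth $O(1+\log^*p)$. For $p\le3$, use $y=p\xi$ with $0\le\xi\le1$.

For $p\ge4$, let $a$ be least such that $\Lambda=\operatorname{lcm}(1,\dots,a)\ge p$. Then $a<p$, $a\le2+\log_2p$ and $\Lambda<ap$. Introduce a variable $w\in[0,\Lambda]$. For each $i\in[a]$, take $\Lambda/i$ fresh $i$-switches and require their outputs to sum to $w$.

Now $w$ is divisible by every $i\le a$, so $w\in\{0,\Lambda\}$. Accordingly, all these switches are at zero or all are at their upper bounds. Finally impose
$$y+y'=w,\qquad 0\le y\le p,\qquad 0\le y'\le\Lambda-p.$$
The result is a $p$-switch. It adds four levels above at most $a^2p$ switches, each with parameter at most $a$. The size and depth bounds follow by induction.

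The vector $u$ of a $p$-switch is a Graver element with an entry $p$. This proves the first assertion.

For the second, take a Unary Bin Packing instance as in Section 6.3. For each item $i$ and bin $j$, let $y_{ij}$ be the output of a $p_i$-switch. Impose $\sum_jy_{ij}=p_i$ and $\sum_iy_{ij}=C$. Group $y_{i1},\dots,y_{ik}$ into one column vertex, and group the bin equations into one row vertex. The pattern is a tree with $t=O(\log^*|I|)$.

An elementary function $g$ may be taken to be a tower of fixed height. Then
$$g(t+k)\le g(2k)+g(2t)\le g(2k)+O(|I|),$$
so the assumed algorithm would put Unary Bin Packing in FPT. This use of depth $\log^*$ follows Frick and Grohe [FG]. ∎
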